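\documentclass{article}

\usepackage{amsmath,amssymb,amsfonts,amsthm,stmaryrd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\numberwithin{equation}{section}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\II}{\mathrm{II}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\tr}{\mathop{\mathrm{tr}}\nolimits}
\newcommand{\vol}{\mathop{\mathrm{vol}}\nolimits}
\newcommand{\tRic}{\widetilde{\mathrm{Ric}}}

\title{Curvature pinching and the convergence of the Ricci flow on manifolds with convex boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We introduce a curvature pinching quantity, built from the determinant and the trace of the complex Jacobi operator, that can be controlled along the Ricci flow both in the interior of a manifold and on a convex umbilic boundary. We then use it to determine the long-time behavior of the flow under Y.~Shen's boundary condition $\II=\tau g$, $\tau>0$, in every dimension $n\ge3$. Each compact weakly PIC1 manifold whose principal curvatures are at least $\tau$, other than the Euclidean ball of radius $1/\tau$, gives rise to such a flow that shrinks to a point and converges after rescaling to a round hemisphere.
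\end{abstract}

\section{Introduction}

This paper is about the long-time behavior of the Ricci flow on a compact $n$-dimensional manifold $M$ with boundary $\partial M$. We first prove two algebraic inequalities for curvature tensors. We then derive from them a counterpart of the differentiable sphere theorem for flows whose boundary stays strictly convex. We begin with the problem and its history.

Consider the Ricci flow equation
\begin{align}\label{RF}
\frac\partial{\partial t}g=-2\Ric .
\end{align}
On a closed manifold, it turns positively curved metrics into round ones. R.~Hamilton~\cite{Ham82} proved this for 3-manifolds of positive Ricci curvature, C.~B\"ohm and B.~Wilking~\cite{BW08} for 2-positive curvature operators, and S.~Brendle and R.~Schoen~\cite{BS09} for pointwise $1/4$-pinched metrics. All these hypotheses imply the condition known as PIC1, under which convergence was established by Brendle~\cite{Bre08}. If $n\ge4$, it means that $M\times\mathbb R$ has positive isotropic curvature. If $n=3$, it means that $\Ric>0$.

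The first boundary value problem for~\eqref{RF} was posed by Y.~Shen~\cite{Shen96}. He required the second fundamental form of $\partial M$ to satisfy
\begin{align}\label{BC}
\II=\tau g
\end{align}
for a constant $\tau$, and he proved short-time existence. A.~Pulemotov~\cite{Pul13} developed the underlying parabolic theory and treated boundaries of constant mean curvature. His construction also allows $\tau$ in~\eqref{BC} to depend on time. He pointed out that the behavior of Shen's solutions for large $t$ was poorly understood, and he raised the question of how the flow acts on manifolds with convex boundary. Later, P.~Gianniotis~\cite{Gia16a,Gia16b} obtained existence, uniqueness, and compactness theorems for flows with prescribed mean curvature and conformal class of $\partial M$.

Convergence results have been much scarcer. If $\tau=0$, one can double $M$ and use the theory of closed manifolds. This covers Shen's convergence theorem for 3-manifolds. Doubling is also the basis of the work of T.-K.A.~Chow~\cite{Chow22}, where the initial metric is arbitrary and the boundary becomes totally geodesic instantly. If $\tau>0$, the double is not a Ricci flow. For this case, J.~Cortissoz~\cite{Cor09} showed that the flow uniformizes the curvature of positively curved 3-manifolds and indicated how to treat $\Ric>0$ under rotational symmetry. The earlier preprint~\cite{Cor07} states the 3-dimensional result for $\Ric>0$ in general. Surfaces were studied in~\cite{Bre02,CM19,BCD26}. We are not aware of an analogous convergence theorem with $\tau>0$ in any dimension $n\ge4$.

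Section~\ref{sec_RF} provides one in all dimensions $n\ge3$. We let $\tau$ be any positive nonincreasing function of time. Theorem~\ref{thm_main} concerns a nonflat, weakly PIC1 initial metric satisfying~\eqref{BC}. It says that the solution becomes extinct at a finite time $T$ and that $g(t)/(2(n-1)(T-t))$ converges smoothly to the unit hemisphere. Theorem~\ref{thm_convex} removes the assumption that the initial boundary is umbilic. It only asks that the principal curvatures be at least $\tau(0)$. Thus, for a suitable $\tau$, it applies to every compact weakly PIC1 manifold with strictly convex boundary. Examples include smooth domains in $\mathbb R^n$ with $\II>0$ and 3-manifolds with $\Ric\ge0$ and $\II>0$. In the closed case, products, K\"ahler manifolds, and symmetric spaces obstruct convergence under a weak curvature inequality. Here, the only exception is the Euclidean ball of radius $1/\tau(0)$.

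The main difficulty is to keep the curvature pinched. Condition~\eqref{BC} forces a Robin-type boundary condition on the curvature tensor, and the usual pinching sets are not adapted to it. This is already visible for Hamilton's inequality $\Ric\ge\delta\,\scal\,g$ in dimension~3; see Remark~\ref{rem_fail}. In Section~\ref{sec_alg}, we measure pinching differently. Given a null vector $w\in\mathbb C^n$, we look at the Hermitian form $J(z,\bar z)=R(z,w,\bar z,\bar w)$ on $w^\perp$, with a rank-one correction, and at the ratio
\begin{align}\label{ratio}
\frac{\det J}{(\tr J)^{n-1}}\,.
\end{align}
Theorem~\ref{thm_int} controls the minimum of this ratio in the interior. Theorem~\ref{thm_bdry} shows that the boundary condition raises the minimum whenever it is small.

The eigenvalues of real Jacobi operators were used to define flag curvature pinching in~\cite{AN09,NW10}. Second variation arguments with complex vectors appear in~\cite{BS09,NW07,Wil13}, and the proof of Theorem~\ref{thm_int} builds on them. As far as we know, the estimate for~\eqref{ratio} is new even on closed manifolds.

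\section{A pinching quantity for curvature tensors}\label{sec_alg}

Fix $n\ge3$ and put $m=n-1$. In this section, $g$ is the Euclidean inner product on $\mathbb R^n$, and all tensors are extended to $\mathbb C^n$ by complex multilinearity. Norms and orthogonal complements refer to the Hermitian product $g(x,\bar y)$. We write $h[z]$ for $h(z,\bar z)$. A vector $w\ne0$ is \emph{null} if $g(w,w)=0$. The symbol $\owedge$ denotes the Kulkarni--Nomizu product, and $I=\frac12g\owedge g$ is the curvature tensor of the unit sphere.

For an algebraic curvature tensor $R$, set
\begin{align*}
K(z,w)=K_R(z,w)=R(z,w,\bar z,\bar w),
\end{align*}
so that $K_I(z,w)=|z\wedge w|^2$. We call $R$ \emph{weakly PIC1} if $K(z,w)\ge0$ whenever $g(w,w)=g(z,w)=0$. It is \emph{strictly PIC1} if the inequality is strict for $z\wedge w\ne0$. A weakly PIC1 tensor satisfies
\begin{align}\label{two_nonneg}
K(x,e_1)+K(x,e_2)=K(x,e_1+ie_2)\ge0
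\end{align}
for real orthonormal $x,e_1,e_2$. Consequently, $\Ric\ge0$ and $|R|\le C(n)\,\scal$.

Given $\epsilon\ge0$ and $N_0\in(0,\infty]$, let $\mathcal K(\epsilon,N_0)$ be the set of all $R$ such that
\begin{align}\label{def_K}
K(z,w)+N_0|g(z,w)|^2\ge\epsilon|z\wedge w|^2
\end{align}
for every $z$ and every null $w$. We agree that $\infty\cdot0=0$, so $\mathcal K(0,\infty)$ is the weakly PIC1 cone. By compactness, every compact set of strictly PIC1 tensors lies in some $\mathcal K(\epsilon,N_0)$ with $0<\epsilon\le N_0<\infty$.

The reaction term in the evolution of the curvature is
\begin{align*}
Q(R)_{ijkl}=\sum_{p,q}\big(R_{ijpq}R_{klpq}+2R_{ipkq}R_{jplq}-2R_{iplq}R_{jpkq}\big).
\end{align*}
We will use the standard identities (see~\cite{Bre10})
\begin{align}\label{Q_ident}
(\Ric_{Q(R)})_{ik}=2\sum_{p,q}R_{ipkq}\Ric_{pq},\qquad
Q(S+\lambda I)=Q(S)+2\lambda\,\Ric_S\owedge g+2m\lambda^2I.
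\end{align}

\subsection{Formulation of the two inequalities}

Fix $N\ge0$ and define
\begin{align*}
\tilde R(x,y,x',y')=R(x,y,x',y')+Ng(x,y)g(x',y'),\qquad \tRic=\Ric+Ng.
\end{align*}
For a null vector $w$, consider the Hermitian form
\begin{align*}
J(z,\bar z')=J_w(z,\bar z')=\tilde R(z,w,\bar z',\bar w).
\end{align*}
Its kernel contains $w$. We regard it as a form on $\mathbb C^n/\mathbb Cw\cong w^\perp$ and take its determinant and trace there. The trace equals $\rho=\tRic[w]$. Assuming that $J_w$ is positive-definite for every null $w$, put
\begin{align*}
F(R,w)=\log\det J_w-m\log\tr J_w.
\end{align*}
This function does not change when $w$ is rescaled. We say that $w$ is a \emph{minimizer} for $R$ if it is a unit null vector at which $F(R,\cdot)$ is smallest. The symbols $dF$ and $d^2F$ stand for the derivatives of $F$ in $R$ with $w$ fixed.

\begin{theorem}\label{thm_int}
Suppose that $\Ric\ge0$ and that $J_w$ is positive-definite for all null $w$. At every minimizer for $R$, we have
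\begin{align*}
dF(Q(R))\ge-2mN.
\end{align*}
\end{theorem}

The second inequality involves a real unit vector $\nu$. Let $H$ be the hyperplane orthogonal to it, and write $x=x^\top+x_\nu\nu$ with $x^\top\in H_{\mathbb C}$. A tensor is \emph{even} or \emph{odd} according to its behavior under the reflection in $H$. For $e\in H$, define the infinitesimal rotation $L_ex=x_\nu e-g(x,e)\nu$. It acts on curvature tensors by
\begin{align*}
(L_eR)(x_1,\ldots,x_4)=\sum_{i=1}^4R(\ldots,L_ex_i,\ldots).
\end{align*}
Set $\mathcal L=\frac12\sum_eL_e^2$, where $e$ runs over an orthonormal basis of $H$. We abbreviate $\nu\otimes\nu$ to $\nu^2$.

\begin{theorem}\label{thm_bdry}
Let $0<\epsilon\le N_0<\infty$, $N=5N_0$, and $b\ge0$. There is a number $\Lambda=\Lambda(n,\epsilon,N_0,b)$ with the following property. If $R\in\mathcal K(\epsilon,N_0)$ is even, $w$ is a minimizer for $R$, and $F(R,w)\le-\Lambda$, then
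\begin{align*}
dF\big(\mathcal LR+(\Ric+\beta g)\owedge\nu^2\big)>0\qquad\text{for all }\beta\in[0,b].
\end{align*}
\end{theorem}

\begin{remark}
On a closed manifold of positive complex sectional curvature, we may take $N=0$. Theorem~\ref{thm_int} and the proof of Proposition~\ref{prop_pinch} below then show that the minimum of~\eqref{ratio} is nondecreasing along the Ricci flow. The parameter $N$ lets us reach PIC1 metrics.
\end{remark}

\subsection{Variations and reflections}

For a curvature tensor $X$, let $X_w(z,\bar z')=X(z,w,\bar z',\bar w)$. Then
\begin{align}\label{dF}
dF(X)=\tr_JX_w-\frac m\rho\tr X_w,
\end{align}
where $\tr_J$ is the trace with respect to $J$. Moreover, $d^2F(X,X)=-|X_w|_J^2+m(\tr X_w)^2/\rho^2$. It follows that
\begin{align}\label{d2F}
d^2F(X,X)=-\Big|X_w-\frac{\tr X_w}\rho J\Big|_J^2\qquad\text{if }dF(X)=0.
\end{align}
If $z_1,\ldots,z_m$ span any complement of $\mathbb Cw$, then
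\begin{align}\label{det_basis}
\det J_w=\frac{|w|^2\det\big(J_w(z_\alpha,\bar z_\beta)\big)}{|\det(w,z_1,\ldots,z_m)|^2}\,.
\end{align}
This formula makes it easy to vary $w$.

\begin{lemma}\label{lem_var}
Let $w$ be a minimizer, and let $z_1,\ldots,z_m$ be $J$-orthonormal. Suppose $g(y,w)=0$, and put $\theta(y)=\tRic(y,\bar w)/\rho$. Then
\begin{align}\label{second_var}
\sum_\alpha\tilde R(z_\alpha,y,\bar z_\alpha,\bar y)-\frac m\rho\tRic[y]
\ge\sum_{\alpha,\beta}|\tilde R(z_\alpha,y,\bar z_\beta,\bar w)|^2-m|\theta(y)|^2-|y\wedge w|^2.
\end{align}
If all the $z_\alpha$ lie in $w^\perp$, then also
\begin{align}\label{first_var}
\sum_\alpha\tilde R(z_\alpha,y,\bar z_\alpha,\bar w)=m\theta(y).
\end{align}
\end{lemma}

\begin{proof}
The null vectors form a complex hypersurface, and $y$ is tangent to it at $w$. Choose a holomorphic curve $w(s)$ of null vectors with $w(0)=w$ and $w'(0)=y$. Compute $F(R,w(s))$ from~\eqref{det_basis}, keeping the $z_\alpha$ fixed. The logarithm of the denominator is harmonic in $s$, while $\partial_s\partial_{\bar s}\log|w(s)|^2=|y\wedge w|^2$ at $s=0$. Hence the inequality $\partial_s\partial_{\bar s}F\ge0$ is~\eqref{second_var}. If $z_\alpha\in w^\perp$, then $|w(s)|^2$ and the denominator have the same logarithmic derivative at $s=0$. In this case, $\partial_sF=0$ is~\eqref{first_var}.
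\end{proof}

Next, suppose $R$ is even and put $B=R(\nu,\cdot,\nu,\cdot)$. Let the indices $a,b,c,d,e$ refer to vectors in $H$. The tensor $L_eR$ is odd, and
\begin{align}\label{LeR}
(L_eR)_{\nu abc}=R_{eabc}-g_{eb}B_{ac}+g_{ec}B_{ab}.
\end{align}
Applying $L_e$ again and summing, we find that $\mathcal LR$ is even and
\begin{align}\label{calL}
(\mathcal LR)_{abcd}=(g\owedge B-2R)_{abcd},\qquad(\mathcal LR)_{\nu a\nu b}=\Ric_{ab}-mB_{ab}.
\end{align}
Given $w$, define $u(z)=z_\nu w-w_\nu z\in H_{\mathbb C}$. Then $z\wedge w=z^\top\wedge w^\top+\nu\wedge u(z)$. For every real symmetric form $h$, we obtain
\begin{align}\label{split}
K(z,w)=K(z^\top,w^\top)+B[u(z)],\qquad K_{h\owedge\nu^2}(z,w)=h[u(z)].
\end{align}

\subsection{Proofs of the inequalities}

\begin{proof}[Proof of Theorem~\ref{thm_int}]
Choose a unitary basis $z_1,\ldots,z_m$ of $w^\perp$ in which $J$ is diagonal, with eigenvalues $c_\alpha>0$. Put
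\begin{align*}
G_{\alpha\beta\gamma}=\tilde R(z_\alpha,\bar z_\gamma,\bar z_\beta,\bar w),\qquad
\theta_\gamma=\theta(\bar z_\gamma),\qquad\omega_\gamma=g(\bar z_\gamma,\bar w).
\end{align*}
Since $w$ is null, $\bar w$ lies in $w^\perp$. Therefore,
\begin{align}\label{omega}
\bar w=\sum_\gamma\omega_\gamma z_\gamma,\qquad\sum_\gamma|\omega_\gamma|^2=1,\qquad\sum_\gamma\theta_\gamma\bar\omega_\gamma=1.
\end{align}

By the definition of $Q$, the number $\frac12K_{Q(R)}(z,w)$ equals
\begin{align*}
\frac12\sum_{p,q}|R(z,w,p,q)|^2+\sum_{p,q}\big(R(z,p,\bar z,q)R(p,w,q,\bar w)-R(z,p,q,\bar w)R(p,w,\bar z,q)\big),
\end{align*}
where $p$ and $q$ run over a real orthonormal basis. For $z=z_\alpha$, the first term is at least
\begin{align*}
K(z_\alpha,w)^2=(c_\alpha-N|\omega_\alpha|^2)^2\ge c_\alpha^2-2Nc_\alpha|\omega_\alpha|^2.
\end{align*}
The second sum does not change if we replace $R$ by $\tilde R$. Indeed, each of its two parts increases by $2NK(z,w)+N^2|g(z,w)|^2$. We make this replacement and perform the contractions with the help of
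$\sum_pp\otimes p=\bar w\otimes w+\sum_\gamma\bar z_\gamma\otimes z_\gamma$. As $\tilde R(w,w,\cdot,\cdot)=0$, the outcome is
\begin{align*}
\frac12K_{Q(R)}(z_\alpha,w)\ge c_\alpha^2-2Nc_\alpha|\omega_\alpha|^2+\sum_\gamma c_\gamma\tilde R(z_\alpha,\bar z_\gamma,\bar z_\alpha,z_\gamma)-\sum_{\beta,\gamma}G_{\alpha\beta\gamma}\overline{G_{\alpha\gamma\beta}}.
\end{align*}
From~\eqref{Q_ident} and~\eqref{omega}, we also get
\begin{align*}
\frac12\Ric_{Q(R)}[w]=\sum_\gamma c_\gamma\Ric[z_\gamma]-N\Ric[w]\le\sum_\gamma c_\gamma\tRic[\bar z_\gamma]-N\rho.
\end{align*}

Introduce the Hermitian pairing $\{X,Y\}=\sum c_\alpha^{-1}X_{\alpha\beta\gamma}\overline{Y_{\alpha\gamma\beta}}$. Formula~\eqref{dF} gives
\begin{align}\label{int_1}
\frac12dF(Q(R))\ge{}&\sum_\gamma c_\gamma+(m-2)N-\{G,G\}\notag\\
&+\sum_\gamma c_\gamma\bigg(\sum_\alpha\frac{\tilde R(z_\alpha,\bar z_\gamma,\bar z_\alpha,z_\gamma)}{c_\alpha}-\frac m\rho\tRic[\bar z_\gamma]\bigg).
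\end{align}
Write $G=G^\circ+D$ with $D_{\alpha\beta\gamma}=c_\alpha\delta_{\alpha\beta}\theta_\gamma$. We apply Lemma~\ref{lem_var} to $y=\bar z_\gamma$ and the basis $c_\alpha^{-1/2}z_\alpha$. Equality~\eqref{first_var} says that $\sum_\alpha c_\alpha^{-1}G^\circ_{\alpha\alpha\gamma}=0$. Hence, by~\eqref{second_var}, the expression in large parentheses in~\eqref{int_1} is at least
\begin{align*}
\sum_{\alpha,\beta}\frac{|G^\circ_{\alpha\beta\gamma}|^2}{c_\alpha c_\beta}-1+|\omega_\gamma|^2.
\end{align*}
The inequality between the arithmetic and geometric means yields
\begin{align*}
\{G^\circ,G^\circ\}\le\sum_{\alpha,\beta,\gamma}\frac{c_\gamma}{c_\alpha c_\beta}|G^\circ_{\alpha\beta\gamma}|^2.
\end{align*}
Since $\{G,G\}=\{G^\circ,G^\circ\}+2\,\mathrm{Re}\{D,G\}-\{D,D\}$, we arrive at
\begin{align}\label{int_2}
\frac12dF(Q(R))\ge(m-2)N+\sum_\gamma c_\gamma|\omega_\gamma|^2-2\,\mathrm{Re}\{D,G\}+\{D,D\}.
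\end{align}

Here $\{D,D\}=\sum c_\gamma|\theta_\gamma|^2$ and $\{D,G\}=\sum\theta_\gamma\overline{G_{\alpha\gamma\alpha}}$. The identity $\sum_\alpha z_\alpha\wedge\bar z_\alpha=\bar w\wedge w$ implies
\begin{align*}
\sum_\alpha G_{\alpha\gamma\alpha}=R(\bar w,w,\bar z_\gamma,\bar w)+mN\omega_\gamma=\big(c_\gamma+(m-1)N\big)\omega_\gamma.
\end{align*}
In view of~\eqref{omega}, the right-hand side of~\eqref{int_2} is equal to $\sum_\gamma c_\gamma|\theta_\gamma-\omega_\gamma|^2-mN$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_bdry}]
Assume the assertion is false. Then there is a sequence of counterexamples $(R,w,\beta)$ with $\delta=e^{F(R,w)}\to0$. We suppress the index of the sequence and pass to subsequences freely. The letters $c$ and $C$ denote positive constants independent of the index.

Every complex 2-plane contains a null vector. Therefore,~\eqref{def_K} gives
\begin{align}\label{basic1}
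K(z,y)\ge-N_0|z\wedge y|^2,\qquad J[z]\ge\epsilon|z\wedge w|^2+4N_0|g(z,w)|^2
\end{align}
for all $z,y$. Also, $\Ric\ge m\epsilon g$, because $R-\epsilon I$ is weakly PIC1. Summing the first inequality over a unitary basis, we deduce that
\begin{align}\label{basic2}
J_{w'}[z]\le C\,\Ric[z]\qquad\text{for every unit null }w'.
\end{align}
As $\det J\ge\epsilon^m$, we have $\rho\to\infty$. Formulas~\eqref{dF} and~\eqref{split} show that $dF(g\owedge\nu^2)\ge-C/\rho$. Setting $P=\Ric\owedge\nu^2$, we conclude that
\begin{align}\label{assume}
dF(\mathcal LR)+dF(P)\le o(1).
\end{align}
Put $\mu=|w_\nu|^2$. Since $w$ and $\bar w$ are orthonormal, $\mu\le\frac12$.

\emph{Step 1: both terms in~\eqref{assume} are bounded.}
Rotating $R$ has the same effect on $F$ as rotating $w$, and $w$ is a minimizer. Thus $dF(L_eR)=0$ and $dF(L_e^2R)+d^2F(L_eR,L_eR)\ge0$. By~\eqref{d2F},
\begin{align}\label{gain}
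dF(\mathcal LR)\ge\frac12\sum_e\big|(L_eR)_w-t_eJ\big|_J^2\ge0
\end{align}
for some real numbers $t_e$.

Let $e_1,\ldots,e_n$ be an orthonormal eigenbasis of $\Ric$ with eigenvalues $\lambda_1\ge\dots\ge\lambda_n$. Take $w'=(e_1+ie_2)/\sqrt2$. Using the minimality of $w$, formula~\eqref{det_basis} with the vectors $e_2,\ldots,e_n$, and~\eqref{basic2}, we obtain
\begin{align*}
\delta(\lambda_1/2)^m\le\det J_{w'}\le C\lambda_2\cdots\lambda_n.
\end{align*}
Hence $\det\Ric\ge c\,\delta\,\scal^{m+1}$.

By~\eqref{split}, $P_w[z]=\Ric[u(z)]$. For $z\in w^\perp$, we have $|u(z)|^2=|z_\nu|^2+\mu|z|^2$. So the map $u:w^\perp\to H_{\mathbb C}$ has singular values $1,\sqrt\mu,\ldots,\sqrt\mu$. Since $\Ric$ is even and $\rho\ge\mu\Ric[\nu]$,
\begin{align*}
\det P_w=\mu^{m-1}\frac{\det\Ric}{\Ric[\nu]}\ge\frac{\mu^m\det\Ric}\rho\,.
\end{align*}
Put $a=\tr_JP_w$. Recalling that $\det J=\delta\rho^m$, we find
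\begin{align}\label{a_lower}
a\ge m\Big(\frac{\det P_w}{\det J}\Big)^{1/m}\ge c\,\mu\Big(\frac\scal\rho\Big)^{1+1/m}.
\end{align}
In particular, $\mu\,\scal/\rho\le Ca^{m/(m+1)}$. Consequently,
\begin{align}\label{dFP}
dF(P)=a-\frac m\rho\big(\Ric[w^\top]+\mu\tr_H\Ric\big)\ge a-m-Ca^{m/(m+1)}.
\end{align}
Together with~\eqref{assume} and~\eqref{gain}, this bounds $a$ and $dF(\mathcal LR)$. The first bound implies
\begin{align}\label{Ric_J}
\Ric[u(z)]\le CJ[z]\qquad\text{for all }z.
\end{align}
Extend $L_e$ to $e\in H_{\mathbb C}$ by linearity. The second bound implies
\begin{align}\label{L_J}
|(L_eR)(z,w,\nu,\bar w)|^2\le C|e|^2J[z]J[\nu]\qquad\text{if }J(z,\nu)=0.
\end{align}

\emph{Step 2: $\Ric[w^\top]/\rho\to0$.}
Suppose instead that $\Ric[w^\top]\ge c\rho$. As $u(\nu)=w^\top$, inequality~\eqref{Ric_J} gives $J[\nu]\ge c\rho$. Let $\zeta\in H_{\mathbb C}$ be a unit vector orthogonal to $w^\top$. Choose $z\in\zeta+\mathbb C\nu$ with $J(z,\nu)=0$, and take $e=\bar\zeta$. Since $L_eR$ is odd,~\eqref{LeR} yields
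\begin{align*}
(L_eR)(z,w,\nu,\bar w)=(L_eR)(\nu,\bar w^\top,\zeta,w^\top)=K(\zeta,w^\top)-B[w^\top].
\end{align*}
Here $B[w^\top]=J[\nu]-N\mu$. By~\eqref{split} and~\eqref{basic1},
\begin{align*}
K(\zeta,w^\top)\le J[z]+N_0|z\wedge w|^2\le CJ[z].
\end{align*}
Now~\eqref{L_J} shows that $J[\nu]-N\le CJ[z]+C\sqrt{J[z]J[\nu]}$. Because $J[\nu]\to\infty$, it follows that $J[z]\ge cJ[\nu]\ge c\rho$. This holds for every $\zeta$ as above, and $z$ depends linearly on $\zeta$. Apply~\eqref{det_basis} to $\nu$ and the vectors $z$ coming from a unitary basis of $\zeta$'s. We get $\det J\ge c\rho^m$, which contradicts $\delta\to0$.

\emph{Step 3: the remaining case.}
We have $\rho=\Ric[w^\top]+\mu\Ric[\nu]+N$, so Step~2 implies $\mu\Ric[\nu]/\rho\to1$. Inequality~\eqref{a_lower} then gives $\mu\ge c$ and $\scal\le C\rho$. We may assume that $w\to w_\infty$, $\mu\to\mu_\infty\in(0,\frac12]$, and $R/\rho\to R_\infty$.

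The tensor $R_\infty$ is even and has nonnegative sectional curvature. Its Ricci tensor satisfies $\Ric_\infty[\nu]>0$. Let $U_0\subset H$ be the kernel of $\Ric_\infty$. Then $R_\infty$ vanishes whenever one of its arguments lies in $U_0$, and $0\ne w_\infty^\top\in(U_0)_{\mathbb C}$. Put
\begin{align*}
U=U_0\oplus\mathbb R\nu,\qquad Y=U^\perp\subset H,\qquad k=\dim Y.
\end{align*}
Note that $\dim U\ge2$. Also, $k\ge1$ because $R_\infty\ne0$.

The space $H_{\mathbb C}$ is a complement of $\mathbb Cw$, and $u(z)=-w_\nu z$ on it. Choose a $J$-orthonormal basis $z_1,\ldots,z_m$ of $H_{\mathbb C}$ whose first $k$ vectors span $Y_{\mathbb C}$. By~\eqref{Ric_J}, $\Ric[z_\alpha]\le C$. Therefore, we may assume that each $z_\alpha$ converges to a vector in $(U_0)_{\mathbb C}$ and that $\sqrt\rho\,z_\alpha\to\zeta_\alpha$ for $\alpha\le k$. Let $Z[z]$ be the sum of $K(z,y)$ over an orthonormal basis of $U$, and let $y_1,\ldots,y_k$ be an orthonormal basis of $Y$. Then
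\begin{align}\label{a_split}
\frac a\mu=\sum_\alpha\Ric[z_\alpha]=\sum_{i,\alpha}K(z_\alpha,y_i)+\sum_\alpha Z[z_\alpha].
\end{align}

Apply~\eqref{second_var} to $y=y_i-g(y_i,w)\bar w$. This vector tends to $y_i$. Furthermore, $g(z_\alpha,y)\to0$ and $\theta(y)\to\Ric_\infty(y_i,\bar w_\infty)=0$. The Hermitian forms $K(z_\alpha,\cdot)$ are bounded, since they are bounded below and have bounded trace. We obtain
\begin{align}\label{Y_part}
\sum_{i,\alpha}K(z_\alpha,y_i)\ge\frac m\rho\tr_H\Ric-k-o(1).
\end{align}

For $\alpha\le k$, the equality $J[z_\alpha]=1$ becomes $\mu_\infty K_{R_\infty}(\zeta_\alpha,\nu)=1$ in the limit. Hence $Z[z_\alpha]\to K_{R_\infty}(\zeta_\alpha,\nu)=1/\mu_\infty$. We claim that
\begin{align}\label{Z_part}
\sum_{\alpha>k}Z[z_\alpha]\ge-\frac12-o(1).
\end{align}
Suppose $l=\dim U\ge3$. Given a real unit vector $x$, choose an orthonormal basis $f_1,\ldots,f_l$ of $U$ with $f_2,\ldots,f_l$ orthogonal to $x$. Then $Z[x]$ is a convex combination of sums of $l-1$ and $l$ sectional curvatures $K(x,\cdot)$ over orthonormal vectors orthogonal to $x$. By~\eqref{two_nonneg}, the real symmetric form $Z$ is nonnegative, and~\eqref{Z_part} holds. Suppose $l=2$. Then $k=m-1$, the vectors $w_\infty,\bar w_\infty$ form a unitary basis of $U_{\mathbb C}$, and $w_\infty^\top$ is a multiple of a real vector. By~\eqref{def_K} and~\eqref{basic1},
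\begin{align*}
Z[z_m]=K(z_m,w_\infty)+K(z_m,\bar w_\infty)\ge-2N_0|g(z_m,w_\infty)|^2\ge-\frac12-o(1).
\end{align*}
This proves the claim.

Combining~\eqref{dFP} with~\eqref{a_split}--\eqref{Z_part}, we find
\begin{align*}
dF(P)\ge k(1-\mu_\infty)-\frac{\mu_\infty}2-o(1)\ge\frac14-o(1).
\end{align*}
This is incompatible with~\eqref{assume} and~\eqref{gain}.
\end{proof}

\section{The Ricci flow}\label{sec_RF}

From now on, $M$ is a compact connected manifold of dimension $n\ge3$ with nonempty boundary. As in~\cite{Pul13}, we take it to be oriented, although this plays no role. We write $\nu$ for the outward unit normal and $\II(X,Y)=g(\nabla_X\nu,Y)$ for the second fundamental form. The letter $R$ denotes the curvature tensor, $d$ is the distance to $\partial M$, and $\Box=\partial_t-\Delta$. At boundary points, we use the notation of Section~\ref{sec_alg} with $H=T\partial M$. Tensors are differentiated in time in Uhlenbeck's moving frames, so that $\Box R=Q(R)$.

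Fix a smooth nonincreasing function $\tau:[0,\infty)\to(0,\infty)$. A \emph{solution} is a family of metrics $g(t)$, smooth up to the boundary, that satisfies~\eqref{RF} and $\II=\tau(t)g$. A solution on $M\times(0,T)$ is \emph{maximal} if it cannot be extended to a larger $T$. It \emph{starts at} a smooth metric $\hat g$ if there are diffeomorphisms $\psi_t$ of $M$ such that $\psi_t^*g(t)\to\hat g$ in $C^2$ as $t\to0$. The diffeomorphisms account for the loss of regularity at $\partial M\times\{0\}$; cf.~\cite{Gia16a}.

\subsection{Formulation of the convergence results}

\begin{theorem}\label{thm_main}
Let $\hat g$ be a nonflat, weakly PIC1 metric on $M$ with $\hat\II=\tau(0)\hat g$. Then there is a maximal solution starting at $\hat g$. Every such solution $g(t)$, $t\in(0,T)$, has the following properties:
\begin{enumerate}
\item The metric $g(t)$ is strictly PIC1 for each $t$, and $T<\infty$.
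\item As $t\to T$, the metrics $g(t)/(2(n-1)(T-t))$ converge in $C^\infty(M)$ to a metric $g_\infty$.
\item The manifold $(M,g_\infty)$ is isometric to a closed hemisphere of the unit sphere.
\end{enumerate}
\end{theorem}

Our second result allows an arbitrary strictly convex boundary at time zero.

\begin{theorem}\label{thm_convex}
Let $\hat g$ be a weakly PIC1 metric on $M$ with $\hat\II\ge\tau(0)\hat g$. Assume $(M,\hat g)$ is not a Euclidean ball of radius $1/\tau(0)$. Then there is a maximal solution $g(t)$, $t\in(0,T)$, such that $(M,g(t))\to(M,\hat g)$ in the Gromov--Hausdorff sense as $t\to0$. It has properties 1--3 of Theorem~\ref{thm_main}.
\end{theorem}

\begin{remark}
If $\tau$ is constant, the excluded ball is a stationary solution. So the exception cannot be dropped.
\end{remark}

\begin{remark}
We do not address uniqueness. We also make no claim of novelty for the diffeomorphism type of $M$, which can be studied by doubling; see~\cite{Chow20,Chow22}. The theorems are about the dynamics of problem~\eqref{RF}--\eqref{BC}.
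\end{remark}

\subsection{The curvature at the boundary and pinching}

The following lemma connects~\eqref{BC} with Theorem~\ref{thm_bdry}. For constant $\tau$, formulas~\eqref{bd_Ric} appear in~\cite{Cor07}; see also~\cite{Shen96}.

\begin{lemma}\label{lem_bd}
Along any solution, $R$ is even on $\partial M$, and the normal line does not depend on $t$. The even part of $\nabla_\nu R$ equals
\begin{align}\label{bd_R}
\tau\mathcal LR+(\tau\Ric-\tau'g)\owedge\nu^2.
\end{align}
Moreover,
\begin{align}\label{bd_Ric}
\nabla_\nu\Ric_{ab}=(\tau\Ric_{\nu\nu}-\tau')g_{ab},\qquad\partial_\nu\scal=2\tau\tr_H\Ric-2m\tau'.
\end{align}
\end{lemma}

\begin{proof}
The Codazzi equation gives $R_{\nu abc}=0$. Thus $R$ is even, $\Ric_{a\nu}=0$, and $\partial_t\nu=\Ric_{\nu\nu}\nu$. Differentiating along $\partial M$, we obtain
\begin{align*}
\nabla_eR_{\nu abc}=-\tau(L_eR)_{\nu abc},\qquad\nabla_a\Ric_{b\nu}=\tau(\Ric_{\nu\nu}g_{ab}-\Ric_{ab}).
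\end{align*}
By the second Bianchi identity and~\eqref{LeR},
\begin{align*}
\nabla_\nu R_{abcd}=\nabla_aR_{\nu bcd}-\nabla_bR_{\nu acd}=\tau(g\owedge B-2R)_{abcd}.
\end{align*}
In fixed coordinates, the variation of the second fundamental form is
\begin{align*}
\partial_t\II_{ab}=-\nabla_\nu\Ric_{ab}+\nabla_a\Ric_{b\nu}+\nabla_b\Ric_{a\nu}-\Ric_{\nu\nu}\II_{ab}.
\end{align*}
The left-hand side equals $\tau'g_{ab}-2\tau\Ric_{ab}$, and the first formula in~\eqref{bd_Ric} follows. Subtracting $\sum_c\nabla_\nu R_{cacb}$ from it, we get
\begin{align*}
\nabla_\nu R_{\nu a\nu b}=\tau(2\Ric_{ab}-mB_{ab})-\tau'g_{ab}.
\end{align*}
Comparison with~\eqref{calL} proves~\eqref{bd_R}. Taking traces gives $\partial_\nu\scal$.
\end{proof}

\begin{remark}\label{rem_fail}
Let $\tau$ be constant. Suppose $\Ric-\delta\,\scal\,g\ge0$ has both $\nu$ and a tangential unit vector $e$ in its kernel, with $0<\delta<\frac12$ and $\scal>0$. By~\eqref{bd_Ric}, the normal derivative of this tensor on $(e,e)$ is $-\tau\delta(1-2\delta)\scal<0$. This is the wrong sign for the maximum principle.
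\end{remark}

The lemma says nothing about the odd part of $\nabla_\nu R$, and we will not need it. Since $R$ is even, extremal vectors at a boundary point come in mirror pairs. Adding the inequalities for the two members of a pair cancels the odd part.

We rely on one known algebraic fact. The sets $\mathcal K(0,N_0)$, $0<N_0\le\infty$, are invariant under the equation $\frac d{dt}S=Q(S)$; see~\cite{BS09,Bre08} and~\cite[Theorem~1]{Wil13}. Thus, if $S\in\mathcal K(0,N_0)$ and a pair $(z,w)$ gives equality in~\eqref{def_K}, then $K_{Q(S)}(z,w)\ge0$. For such a pair,~\eqref{Q_ident} implies
\begin{align}\label{Q_shift}
K_{Q(S+\lambda I)}(z,w)\ge2\lambda\big(\Ric_S[z]+\Ric_S[w]\big)\qquad\text{if $z,w$ are orthonormal.}
\end{align}

\begin{lemma}\label{lem_preserve}
If a solution starts at a metric whose curvature lies in $\mathcal K(\epsilon,N_0)$, then its curvature lies in $\mathcal K(\epsilon,N_0)$ at all times.
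\end{lemma}

\begin{proof}
Fix $t_1<T$. For $t\in(0,t_1]$, the curvature is bounded, and $d$ is smooth with $|\Box d|\le C$ in a collar of fixed width. Let $\chi(d)$ equal $d$ near $\partial M$ and be constant outside the collar. Given $C_1$, choose $C_2$ so that $\phi=\exp(C_2t-C_1\chi(d))$ satisfies $\Box\phi\ge C_1\phi$. Note that $\partial_\nu\phi=C_1\phi$.

Take $\eta>0$ with $\eta\phi\le1$, and put $S=R-(\epsilon-\eta\phi)I$. For small $t$, the inequality defining $\mathcal K(0,N_0)$ holds strictly for $S$ on all orthonormal pairs $(z,w)$ with $w$ null. Suppose that equality occurs for the first time at some point and some such pair. Then $\Ric_S\ge0$ there. Extend $z$ and $w$ by parallel transport along radial geodesics and in time, and set $f=K_S(z,w)$.

At an interior point, we have $\Box f\le0$. On the other hand,~\eqref{Q_shift} gives $\Box f\ge(C_1-C)\eta\phi$ with $C$ independent of $C_1$. At a boundary point, $\partial_\nu f\le0$ for the pair and for its mirror image. Since $\mathcal LI=0$, Lemma~\ref{lem_bd} yields
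\begin{align}\label{bd_touch}
0\ge\tau K_{\mathcal LS}(z,w)+\tau\Ric[u(z)]-\tau'|u(z)|^2+\eta\,\partial_\nu\phi.
\end{align}
The first term is nonnegative because rotating the pair cannot decrease $K_S$. Also, $\Ric\ge-m\eta\phi\,g$. So the right-hand side is at least $(C_1-m\tau(0))\eta\phi$. Both cases are impossible if $C_1$ is large. It remains to let $\eta\to0$.
\end{proof}

\begin{lemma}\label{lem_strict}
A solution on $M\times(0,T)$ that starts at a nonflat, weakly PIC1 metric is strictly PIC1, and $T<\infty$.
\end{lemma}

\begin{proof}
The solution is weakly PIC1 by Lemma~\ref{lem_preserve}. Hence $\partial_\nu\scal\ge0$. Since $\Box\,\scal\ge\frac2n\scal^2$, the strong maximum principle and Hopf's lemma show that $\scal>0$ on $M\times(0,T)$. Comparison with an ordinary differential equation gives $T<\infty$.

Consider a boundary point. If $\Ric[x]=0$, then $(\nabla_\nu\Ric)[x]\le0$. If $\Ric_{\nu\nu}$ vanished,~\eqref{bd_Ric} would give $\nabla_\nu\Ric_{\nu\nu}=2\tau\,\scal-m\tau'>0$. So $\Ric_{\nu\nu}>0$. Now~\eqref{bd_Ric} excludes tangential vectors from the kernel of $\Ric$ as well. As $\Ric$ is even, it is positive-definite.

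Suppose $K(z,w)=0$ at this point for an orthonormal pair with $g(w,w)=g(z,w)=0$. Inequality~\eqref{bd_touch} holds with $S=R$ and $\eta=0$. It forces $u(z)=0$ and $K_{\mathcal LR}(z,w)=0$. In particular, every such pair is tangential. It follows that $K(\nu,e_1+ie_2)>0$ for orthonormal $e_1,e_2\in H$, that is, the sum of any two eigenvalues of $B$ on $H$ is positive. But then~\eqref{calL} gives $K_{\mathcal LR}(z,w)=B[z]+B[w]>0$. Thus $R$ is strictly PIC1 on $\partial M$.

Let $\ell\ge0$ be the largest number such that $R-\ell I$ is weakly PIC1. At each interior point, the parallel extension of an extremal pair gives a smooth upper barrier $K(z,w)$ for $\ell$. By~\eqref{Q_shift}, $\Box\ell\ge0$ in the viscosity sense. Since $\ell>0$ near $\partial M$, the strong maximum principle implies $\ell>0$ everywhere.
\end{proof}

We can now prove the central estimate.

\begin{proposition}\label{prop_pinch}
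Let $g(t)$ be as in Lemma~\ref{lem_strict}, and fix $t_0\in(0,T)$. There are $0<\epsilon\le N_0<\infty$ and $\delta>0$ such that, on $M\times[t_0,T)$, we have $R\in\mathcal K(\epsilon,N_0)$ and
\begin{align*}
\det J_w\ge\delta(\tr J_w)^m
\end{align*}
for all null $w$. Here $J_w$ is defined with $N=5N_0$.
\end{proposition}

\begin{proof}
Lemmas~\ref{lem_preserve} and~\ref{lem_strict} provide $\epsilon$ and $N_0$. Take $\Lambda$ from Theorem~\ref{thm_bdry} with $b=\max_{[0,T]}(-\tau'/\tau)$. For $t_1<T$, minimize $F(R,w)+(2mN+1)t$ over all unit null vectors above $M\times[t_0,t_1]$. Assume the minimum is attained at a time later than $t_0$. Extend the minimizing vector by parallel transport as before.

If the point is interior, then $dF(\nabla_iR)=0$. By~\eqref{d2F},
\begin{align*}
0\le\Delta F=dF(\Delta R)+\sum_id^2F(\nabla_iR,\nabla_iR)\le dF(\Delta R).
\end{align*}
Theorem~\ref{thm_int} gives $\partial_tF\ge dF(Q(R))\ge-2mN$, which contradicts minimality.

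Hence the point lies on $\partial M$, and $dF(\nabla_\nu R)\le0$ both at $w$ and at its mirror image. So $dF$ is nonpositive on the tensor~\eqref{bd_R}. Theorem~\ref{thm_bdry} implies $F>-\Lambda$ at this point. We have obtained a lower bound for $F$ that does not depend on $t_1$.
\end{proof}

\subsection{Existence, regularity, and noncollapsing}

We now collect the analytic tools needed for a blow-up argument. The first lemma is essentially contained in~\cite{Shen96,Pul13}.

\begin{lemma}\label{lem_exist}
If $\hat\II=\tau(0)\hat g$, there is a solution starting at $\hat g$. A solution that is smooth on $M\times(0,t_1]$ extends past $t_1$.
\end{lemma}

\begin{proof}
For a smooth family of background metrics $\tilde g$, consider the Ricci--DeTurck equation for $\bar g$ with the vector field $W^k=\bar g^{ij}(\bar\Gamma_{ij}^k-\tilde\Gamma_{ij}^k)$. In Fermi coordinates of the initial metric, impose
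\begin{align*}
\bar g_{an}=0,\qquad\bar\II=\tau\bar g,\qquad W^n=0\qquad\text{on }\partial M.
\end{align*}
The last two conditions express $\partial_n\bar g_{ab}$ and $\partial_n\bar g_{nn}$ as smooth functions of $(x,t,\bar g)$. We thus have a quasilinear parabolic system with scalar symbol, a Dirichlet condition in a subbundle, and a nonlinear Neumann condition in its complement. The initial metric satisfies both. By~\cite[Theorem~2.1 and its proof]{Pul13}, such a problem has a short-time solution in $W^{2,1}_q$, $q>n+2$, and a solution in this class is smooth after the initial time. Since $W$ is tangent to $\partial M$, pulling $\bar g$ back by the flow of $-W$ solves~\eqref{RF}--\eqref{BC}.

For the first assertion, take $\tilde g=\hat g$ and normalize the flow of $-W$ at a positive time. Each component of $\bar g$ solves a scalar equation with H\"older coefficients. The Neumann data lie in $C^{1+\alpha,(1+\alpha)/2}$. The Dirichlet components satisfy the first-order compatibility condition, because the Codazzi equation gives $\Ric_{an}=0$ for $\hat g$ on $\partial M$. Schauder theory~\cite[Chapter~IV]{LSU68} implies $\bar g(t)\to\hat g$ in $C^2$.

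For the second assertion, let $\tilde g$ be any smooth extension of $g$ past $t_1$, and start at $t_1$. The family $g$ solves the same problem for $t\le t_1$, with $W=0$. The concatenation lies locally in $W^{2,1}_q$ and is therefore smooth.
\end{proof}

\begin{lemma}\label{lem_collar}
Suppose $\Ric\ge0$ and $\II=\tau g$ with $\tau>0$. If $\partial M$ has no focal points within distance $r$, the normal exponential map embeds $\partial M\times[0,r]$ in $M$.
\end{lemma}

\begin{proof}
Otherwise, a cut point $x$ closest to $\partial M$ has $d(x)\le r$. It is reached by two minimizing normal geodesics, which define smooth local distance functions $d_1,d_2$. The sets $\{d_1<d(x)\}$ and $\{d_2<d(x)\}$ are disjoint near $x$. Hence $\nabla d_1=-\nabla d_2$ and $\Delta d_1+\Delta d_2\ge0$ at $x$. But the Riccati equation gives $\Delta d_i\le-m\tau$.
\end{proof}

In particular, if $|R|\le1$ and $\tau\le1$, then $d$ is smooth with bounded Hessian in a collar of width $r_0(n)$. If the metric is flat, it takes the form $ds^2+(1-\tau s)^2g|_{\partial M}$ for $s<1/\tau$, and $M$ must be a Euclidean ball of radius $1/\tau$.

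The boundary estimates of~\cite{Gia16b} require control of the conformal class of $\partial M$, which~\eqref{BC} does not supply. We give a direct argument using coordinates that solve the heat equation.

\begin{lemma}\label{lem_Shi}
Consider a solution on $M\times[-1,0]$ with $\Ric\ge0$, $|R|\le1$, and $0<\tau\le1$. Then $|\nabla^kR|\le C_k$ at $t=0$. The constants depend only on $n$, $k$, and bounds for the derivatives of $\tau$.
\end{lemma}

\begin{proof}
Assume first that $|\nabla R|\le2$. By Shi's interior estimates~\cite{Shi89}, it suffices to work near a boundary point. Pull the solution back to a half-ball of uniform size by the exponential map of $\partial M$ and the normal exponential map at $t=0$. The resulting coordinates $y$ need not be injective. In them, $g$ is uniformly equivalent to the Euclidean metric, $|\partial_yg|+|\partial_tg|\le C$ for all $t$, and $g_{an}=0$ on the boundary. After a fixed dilation and a cut-off, we may assume that $g$ is defined on $\mathbb R^n_+\times[-4,0]$, is $\eta$-close to the Euclidean metric in $C^1$, and is a solution for $|y|<3$. Here $\eta$ is as small as we wish.

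Solve $\Box x^i=0$ with $x^i=y^i$ at $t=-4$ and with $x^n=0$, $\partial_\nu x^a=0$ on the boundary. Put $p=n+3$ and $q=p^2$. Linear theory~\cite[Chapter~IV]{LSU68} gives $\|x-y\|_{W^{2,1}_q}\le C\eta$. Thus the $x^i$ are coordinates. The functions $h^{ij}=g(\nabla x^i,\nabla x^j)$ are bounded in $C^{\alpha,\alpha/2}$ with $\alpha=1-(n+2)/q>1-1/p$, and their spatial gradients are bounded in $L^q$. In the variables $(x,t)$, Bochner's formula $\Box h^{ij}=-2\langle\nabla^2x^i,\nabla^2x^j\rangle$ reads
\begin{align}\label{heat_sys}
\partial_th^{ij}-h^{kl}\partial_k\partial_lh^{ij}=-2h^{kr}h^{ls}\Gamma^i_{kl}\Gamma^j_{rs}.
\end{align}
On $\{x^n=0\}$, we have $\nu=-\sqrt{h^{nn}}\,\partial_n$ and $\Delta x^n=0$. Using~\eqref{BC}, we compute
\begin{align}\label{heat_bc}
h^{an}=0,\qquad\partial_\nu h^{ab}=-2\tau h^{ab},\qquad\partial_\nu h^{nn}=-2m\tau h^{nn}.
\end{align}
The right-hand side of~\eqref{heat_sys} is bounded in $L^p$, and the Neumann data are bounded in $C^{\alpha,\alpha/2}$. Local estimates for scalar Dirichlet and Neumann problems bound $h$ in $W^{2,1}_p$. Schauder estimates then bound all its derivatives on a smaller cylinder. This proves the lemma when $|\nabla R|\le2$.

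In general, let $A$ be the maximum of $(t+1)^{1/2}|\nabla R|^{1/3}$, and suppose $A\ge2$. Rescale so that $|\nabla R|=1$ at a point of maximum. On the preceding unit time interval, $|\nabla R|\le2$ and $|R|\le A^{-2}$, while the bounds on $\tau$ only improve. So $|\nabla^2R|\le C$ at the final time. By Lemma~\ref{lem_collar}, geodesics of uniform length issue from our point in a cone of directions of uniform aperture. Interpolation along them gives $1\le C/A$. Thus $A$ is bounded, and a fixed rescaling reduces the lemma to the first case.
\end{proof}

\begin{lemma}\label{lem_compact}
Let $g_j$ be solutions on $M$ with $\Ric\ge0$ and boundary functions $\tau_j>0$, defined on time intervals that exhaust $(t_-,t_+]$. Assume that, on compact subintervals, the curvatures are uniformly bounded and $\tau_j\to\tau_\infty$ smoothly. Assume also that the volumes of unit balls at time $t_+$ are bounded below by a positive constant. For any base points, a subsequence converges in the smooth pointed Cheeger--Gromov sense to a complete Ricci flow with $\II=\tau_\infty g$ on its possibly empty boundary. If $\tau_\infty=0$, the double of the limit is a smooth Ricci flow.
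\end{lemma}

Here and below, the double of a manifold without boundary means the manifold itself.

\begin{proof}
Lemma~\ref{lem_collar} gives collars of uniform width that are uniformly bi-Lipschitz to products. Hence small balls in $\partial M$ obey a lower volume bound. By~\cite{CGT82}, the injectivity radii of $\partial M$, and of $M$ away from $\partial M$, are bounded below. Together with Lemma~\ref{lem_Shi}, this provides normal and Fermi charts of uniform size with uniform $C^k$ bounds. The limit is then extracted as in~\cite{Ham95,Gia16b}.

Suppose $\tau_\infty=0$. Near a boundary point of the limit, construct the coordinates $x$ as above. Extend $h^{an}$ oddly and the other components evenly across $\{x^n=0\}$. By~\eqref{heat_bc}, the extension lies in $W^{2,1}_\infty$. It solves~\eqref{heat_sys}, so it is smooth. The points of the manifold move in these coordinates with the smooth velocity $-h^{kl}\Gamma^i_{kl}$. Therefore, the doubled flow is smooth in the chart obtained by freezing $x$ at one time. The transition maps between such charts are isometries of smooth metrics and hence smooth.
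\end{proof}

\begin{lemma}\label{lem_kappa}
For a solution on $M\times[t_0,T)$ with $\Ric\ge0$ and $T<\infty$, there is $\kappa>0$ such that $\vol B(x,r)\ge\kappa r^n$ at time $t$ whenever $r\le1$ and $\scal(\cdot,t)\le r^{-2}$ on $B(x,r)$.
\end{lemma}

\begin{proof}
We check that Perelman's argument~\cite{Per02} applies. Let $s'=-1$, and let $\varphi=(4\pi s)^{-n/2}e^{-f}$ solve $-\partial_t\varphi=\Delta\varphi-\scal\,\varphi$ with $\partial_\nu\varphi=0$ and unit mass. Put
\begin{align*}
v=\big(s(2\Delta f-|\nabla f|^2+\scal)+f-n\big)\varphi.
\end{align*}
Its integral is the entropy $\mathcal W$. The normal line is fixed, so $\partial_\nu\partial_tf=0$. The equation for $f$ then gives $\partial_\nu\Delta f=\partial_\nu|\nabla f|^2-\partial_\nu\scal$. Also, $\partial_\nu|\nabla f|^2=-2\tau|\nabla f|^2$. Integrating the identity of~\cite[Proposition~9.1]{Per02}, we obtain
\begin{align*}
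\frac{d\mathcal W}{dt}=2s\int_M\Big|\Ric+\nabla^2f-\frac g{2s}\Big|^2\varphi+s\int_{\partial M}\big(2\tau|\nabla f|^2+\partial_\nu\scal\big)\varphi\ge0.
\end{align*}
The Sobolev inequality on $(M,g(t_0))$ bounds $\mathcal W$ from below at time $t_0$ for $s\le T+1$. Smooth functions with vanishing normal derivative are dense in $W^{1,2}(M)$. So the same bound holds at later times for $s\le1$ and all test functions $\sqrt\varphi\in W^{1,2}(M)$ of unit norm. Take $s=r^2$ and let $\sqrt\varphi$ be a normalized cut-off function of $B(x,r)$. This gives the assertion, since $\vol B(x,r)\le2^n\vol B(x,r/2)$. The last inequality is the Bishop--Gromov comparison. It is valid because shortest paths between interior points avoid a strictly convex boundary.
\end{proof}

\subsection{Proofs of the convergence results}

We will use three known facts about manifolds without boundary of dimension $n\ge3$.
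\begin{enumerate}
\item[(A)] A complete manifold of nonnegative complex sectional curvature on which $R-c\,\scal\,I$ is weakly PIC1 for some $c>0$ is flat or compact~\cite{LT25}.
\item[(B)] A compact ancient Ricci flow on which $R-c\,\scal\,I$ is weakly PIC1 for a fixed $c>0$ has constant sectional curvature~\cite{BHS11}.
\item[(C)] A complete, nonflat, weakly PIC1 ancient Ricci flow of bounded curvature does not have Euclidean volume growth~\cite[Lemma~4.2]{BCW19}. For $n=3$, see~\cite[Section~11.4]{Per02}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Lemma~\ref{lem_exist} produces a solution, which we extend to a maximal one. Let $g(t)$ be any maximal solution starting at $\hat g$. Property~1 is Lemma~\ref{lem_strict}. If the curvature stayed bounded as $t\to T$, Lemma~\ref{lem_Shi} would extend $g$ smoothly to $t=T$, and Lemma~\ref{lem_exist} would extend it further. Hence $\scal$ is unbounded.

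\emph{Step 1: the blow-up limits.}
Fix $t_0\in(0,T)$. Call $t$ a record time if the maximum of $\scal$ over $M\times[t_0,t]$ is attained at time $t$. Take any record times $t_j\to T$, and rescale so that the maximum equals~1. The rescaled boundary functions tend to zero smoothly. By Lemmas~\ref{lem_compact} and~\ref{lem_kappa}, a subsequence based at the points of maximum converges. The double of the limit is a complete nonflat ancient Ricci flow.

The constants $N_0$ and $N$ of Proposition~\ref{prop_pinch} scale to zero. So the limit has nonnegative complex sectional curvature and satisfies $\det R_w\ge\delta(\tr R_w)^m$. The smallest eigenvalue of $R_w$ on $w^\perp$ is therefore at least $\delta\tr R_w$. In other words,
\begin{align*}
K(z,w)\ge\delta\,\Ric[w]\,|z\wedge w|^2\qquad\text{for unit null }w.
\end{align*}
Choose a unit null $w_0$ with $\Ric[w_0]\ge\scal/n$. For every unit $z$,
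\begin{align*}
\Ric[z]\ge K(z,w_0)+K(z,\bar w_0)\ge\delta\,\scal/n.
\end{align*}
Thus all complex sectional curvatures are at least $\delta^2\scal/n$.

By (A) and (B), the double is a spherical space form $S^n/\Gamma$. The limit is compact, so it is diffeomorphic to $M$ and has nonempty boundary. The preimage of this boundary in $S^n$ is a disjoint union of great hyperspheres, hence a single one. The group $\Gamma$ preserves each of the two hemispheres and therefore fixes their poles. So $\Gamma$ is trivial, and the limit is a round hemisphere.

It follows that $\partial_t\scal>0$ on $M$ at every record time close to $T$. The set of such times is closed and open to the right, so it contains an interval $[t_1,T)$. Consequently, the rescaled metrics tend to a hemisphere in the Cheeger--Gromov sense as $t\to T$. In particular, $\partial_t\scal=(\frac2n+o(1))\scal^2$ and $(T-t)\scal\to\frac n2$ uniformly on $M$.

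\emph{Step 2: a rate of convergence.}
Write $R=E+kI$ with $k=\scal/(nm)$. Then $(T-t)k\to\frac1{2m}$ and $(T-t)|E|\to0$. The tensor $\Ric_E\owedge g$ is $n-2$ times the traceless Ricci component of $E$. By~\eqref{Q_ident},
\begin{align*}
\Box|E|^2\le\big(4(n-2)k+C|E|\big)|E|^2=\Big(2-\frac2m+o(1)\Big)\frac{|E|^2}{T-t}\,.
\end{align*}
Put $\sigma=1/n$ and $f=(T-t)^2|E|^2$. For $t$ close to $T$, we have $\Box f\le-\sigma f/(T-t)$. Since $E$ is even on $\partial M$, Lemma~\ref{lem_bd} gives $|\partial_\nu f|<C_1$ for some constant $C_1$.

The function $d$ is smooth in a collar of width $c\sqrt{T-t}$, where $|\Box d|\le C/\sqrt{T-t}$. Let $\phi=\sqrt{T-t}\,\chi(d/\sqrt{T-t})$, with $\chi\ge0$ equal to the identity near~0 and constant on $[c/2,\infty)$. Then
\begin{align*}
\partial_\nu\phi=-1,\qquad0\le\phi\le C\sqrt{T-t},\qquad|\Box\phi|\le C/\sqrt{T-t}.
\end{align*}
The function $f_1=(T-t)^{-\sigma}(f+C_1\phi)$ satisfies $\partial_\nu f_1<0$ and $\Box f_1\le C(T-t)^{-\sigma-1/2}$. As $\sigma<\frac12$, it is bounded. Therefore, $f\le C(T-t)^\sigma$.

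The metrics $\bar g=g/(T-t)$ have uniformly bounded geometry of all orders. By interpolation, the tensor $E$ of $\bar g$ and each of its covariant derivatives are $O((T-t)^{\sigma/4})$. The contracted Bianchi identity gives the same bound for the derivatives of the scalar curvature of $\bar g$. For the original flow, we infer that $\partial_t(1/\scal)=-\frac2n+O((T-t)^{\sigma/4})$, and so $(T-t)\scal=\frac n2+O((T-t)^{\sigma/4})$. Hence
\begin{align*}
\partial_t\bar g=\frac{\bar g-2\Ric}{T-t}
\end{align*}
and all its covariant derivatives are $O((T-t)^{\sigma/4-1})$ with respect to $\bar g$. This is integrable, so $\bar g$ converges in $C^\infty(M)$. Step~1 identifies the limit, and properties~2 and~3 follow.
\end{proof}

To prove the second theorem, we approximate $\hat g$ by metrics with umbilic boundary. Similar deformations, with a totally geodesic outcome, appear in~\cite{Chow20}. The passage to the limit follows the strategy of M.~Simon~\cite{Sim12}.

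\begin{proof}[Proof of Theorem~\ref{thm_convex}]
\emph{Step 1: making the inequalities strict.}
Let $x$ be an interior point of $(M,\hat g)$, and let $\gamma$ be a shortest geodesic from $\partial M$ to $x$. Varying $\gamma$ along parallel fields, we obtain a smooth upper barrier for $d$ at $x$. Its Hessian $h$ satisfies $h(\gamma',\cdot)=0$ and
\begin{align*}
h(X,X)=-\hat\II(X,X)-\int_\gamma K(X,\gamma')
\end{align*}
for parallel $X$ orthogonal to $\gamma'$. The form $h$ is bounded uniformly in $x$. By~\eqref{two_nonneg}, the sum of any two of its eigenvalues on $\gamma'^\perp$ is at most $-2\tau(0)$.

For large $L$, the function $e^{-Ld}$ thus has lower barriers with bounded Hessians whose two smallest eigenvalues add up to at least a positive constant. In other words, it is strictly 2-convex. By Wu's approximation theorem~\cite{Wu87}, such a function can be approximated by smooth strictly 2-convex functions. Let $f$ be one of them, defined on the interior of $M$. Up to a positive factor, the curvature tensor of $e^{-2sf}\hat g$ is $\hat R+s\nabla^2f\owedge\hat g+O(s^2)$. For each small $r>0$, this metric is strictly PIC1 on $\{d\ge r\}$ when $s>0$ is small enough.

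Identify $\{d\ge r\}$ with $M$ by a diffeomorphism close to the identity, and scale the metric down slightly. We see that $\hat g$ is a smooth limit of strictly PIC1 metrics with $\II>\tau(0)g$.

\emph{Step 2: making the boundary umbilic.}
Let $g$ be one of these metrics. Write $g=ds^2+\gamma_s$ in a collar, and put $D=\II-\tau(0)\gamma_0>0$. Choose a cut-off function $\chi$ that equals~1 near $s=0$, and define
\begin{align*}
g_j=g+2j^{-1}(1-e^{-js})\chi(s)D.
\end{align*}
Then $g_j\to g$ in $C^0$, and the second fundamental form of $g_j$ is $\tau(0)\gamma_0$. Set $p=e^{-js}$ and $X=R_{g_j}-R_g$. Note that $sp\to0$ uniformly. The Gauss, Codazzi, and Riccati equations give, uniformly in the collar,
\begin{align*}
X_{abcd}&=\tfrac12p\big(D\owedge(2\II-pD)\big)_{abcd}+o(1),\\
X_{sabc}&=O(p)+o(1),\\
X_{sasb}&=jpD_{ab}+O(p)+o(1).
\end{align*}
Both $D$ and $2\II-pD$ are uniformly positive-definite. On a unit bivector $\omega+\partial_s\wedge u$ with $\omega$ and $u$ tangential, the quadratic form $X$ is therefore at least
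\begin{align*}
p\big(c|\omega|^2-C|\omega||u|+(cj-C)|u|^2\big)-o(1)\ge-o(1).
\end{align*}
So $g_j$ is strictly PIC1 for large $j$.

\emph{Step 3: uniform estimates.}
Apply Theorem~\ref{thm_main} to a diagonal sequence of these metrics. After pulling back by diffeomorphisms and shifting time by small amounts $t_j\to0$, we get strictly PIC1 solutions $g_j(t)$ that are smooth on $M\times[0,T_j)$. Their boundary functions are $\tau(t+t_j)$, their curvatures blow up at $T_j$, and $g_j(0)\to\hat g$ in $C^0$. Their diameters are uniformly bounded, since $\Ric\ge0$.

Fix a coordinate cube in the interior of $M$. Choose $a>0$ so that its opposite faces are at distance at least $3a$ in every $(M,g_j(0))$. Besicovitch's inequality~\cite[Section~5.6]{BBI01} says that the volume of a Riemannian cube is no less than the product of the distances between its opposite faces. In particular, $\vol(M,g_j(0))\ge(3a)^n$.

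We claim there is a number $A$, independent of $j$, such that $|R|\le A/t$ as long as $t\le1$ and $\vol(M,g_j(t))\ge a^n$. If not, rescale at points where $t|R|$ attains larger and larger maxima. By the Bishop--Gromov inequality, the volume ratios of balls are uniformly bounded below up to a fixed radius before rescaling. Lemma~\ref{lem_compact} yields a limit whose double contradicts~(C).

While this bound holds, the distance estimate of~\cite[Lemma~8.3]{Per02} gives
\begin{align}\label{dist}
\mathrm{dist}_{g_j(0)}-C(n)\sqrt{At}\le\mathrm{dist}_{g_j(t)}\le\mathrm{dist}_{g_j(0)}.
\end{align}
It applies because shortest paths between interior points avoid $\partial M$. Choose $t_*\in(0,1]$ with $C(n)\sqrt{At_*}\le a$. For $t\le t_*$, Besicovitch's inequality improves the volume bound $a^n$ to $(2a)^n$. By continuity, $T_j>t_*$, and all these estimates hold on $(0,t_*]$.

Lemma~\ref{lem_compact} now produces a weakly PIC1 solution $g(t)$ for $t\in(0,t_*]$. It is defined on $M$, as the diameters are bounded. By~\eqref{dist}, $(M,g(t))\to(M,\hat g)$ in the Gromov--Hausdorff sense as $t\to0$. If $g(t)$ were flat for a sequence of times tending to zero, the corresponding manifolds would be Euclidean balls of radius $1/\tau(t)$. Then $(M,\hat g)$ would be the excluded ball. Hence $g(t)$ is nonflat for all small $t$. We extend it to a maximal solution and apply Theorem~\ref{thm_main} from each small positive time.
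\end{proof}

\end{document}
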